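\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Eg}[Thm]{Example}
\numberwithin{equation}{section}

\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\P{\mathbb P}
\def\Qb{\overline{\mathbb Q}}
\def\sA{\mathcal A}
\def\sC{\mathcal C}
\def\sD{\mathcal D}
\def\sE{\mathcal E}
\def\sL{\mathcal L}
\def\sR{\mathcal R}
\def\eps{\varepsilon}
\def\bx{\mathbf x}
\def\by{\mathbf y}
\def\wt{\widetilde}
\def\Gal{{\rm Gal}}
\def\Lip{{\rm Lip}}
\def\Spec{{\rm Spec}\,}

\begin{document}
\title{Growth of the space spanned by characteristic exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a non-exceptional complex rational map of degree $d\geq2$. Ji, Xie and Zhang proved that the characteristic exponents of $f$ span an infinite-dimensional $\Q$-vector space. We show that the cycles of period $n$ alone span a space of dimension at least $\kappa d^n/n^6$ for some $\kappa>0$ and all large $n$. The exponential rate is optimal. When $f$ is not postcritically finite, we prove that, outside a finite set of cycles, any $N$ cycles span a space of dimension at least $N/2k$, where $k\leq2d-2$ counts the independent infinite critical orbits. As applications, such a map has only finitely many cycles with length in a given finitely generated field, and the multipliers of a postcritically infinite polynomial $z^d+a$ are multiplicatively independent once finitely many cycles are removed.
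\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout, $f:\P^1\to\P^1$ is a complex rational map of degree $d\geq2$. The purpose of this paper is to measure how many of its characteristic exponents are linearly independent over $\Q$.

\subsection{Cycles and their characteristic exponents}
Let $c$ be a cycle of $f$ of exact period $n$. Its \emph{multiplier} is $\rho(c)=(f^n)'(x)$ for $x\in c$, and its \emph{length} is $|\rho(c)|$. If $\rho(c)\neq0$, its \emph{characteristic exponent} is $\chi(c)=n^{-1}\log|\rho(c)|$. Let $\sC_n$ be the set of cycles of exact period $n$. Since $f$ has finitely many non-repelling cycles, $\#\sC_n\sim d^n/n$, and for large $n$ no multiplier of period $n$ vanishes.

For a set $\sC$ of cycles with nonzero multipliers and a subfield $F\subseteq\C$, put
$$V(\sC):={\rm span}_\Q\{\chi(c):c\in\sC\},\qquad\Lambda(F):={\rm span}_\Q\{\log|a|:a\in F^*\},$$
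and let $V_F(\sC)$ be the image of $V(\sC)$ in $\R/\Lambda(F)$. Thus
$$\dim V_F(\sC)\leq\dim V(\sC)\leq\#\sC.$$

\subsection{Exceptional and postcritically finite maps}
The map $f$ is \emph{exceptional} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or to $\pm T_d$, with $T_d$ the Chebyshev polynomial. It is \emph{postcritically finite} (PCF) if all its critical points are preperiodic. The exceptional maps are the PCF maps with parabolic orbifold \cite{DH,Mil}.

We write $k(f)$ for the number of grand orbits containing a non-preperiodic critical point. So $k(f)\leq2d-2$, and $k(f)=0$ exactly when $f$ is PCF.

\subsection{Statement of the main results}
Our first theorem determines the exponential growth rate of $\dim V(\sC_n)$.

\begin{Thm}\label{thmgrowth}
Suppose that $f$ is not exceptional, and let $F\subset\C$ be a finitely generated field. There is $\kappa>0$ such that, for all large $n$,
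$$\dim V(\sC_n)\geq\dim V_F(\sC_n)\geq\kappa\,\frac{d^n}{n^6}.$$
In particular,
$$\lim_{n\to\infty}\frac1n\log\dim V(\sC_n)=\log d.$$
If $f$ is not PCF, the lower bound holds with $d^n/n$ in place of $d^n/n^6$.
\end{Thm}

The last assertion is a special case of the next theorem, in which the cycles may be chosen arbitrarily.

\begin{Thm}\label{thmnonpcf}
Suppose that $k:=k(f)\geq1$. Let $F\subset\C$ be a finitely generated field and let $D\geq1$. There is a finite set $\sE$ of cycles, containing those with multiplier $0$, such that every finite set $\sC$ of cycles disjoint from $\sE$ has the following properties:
\begin{enumerate}
\item the group generated by $\{\rho(c):c\in\sC\}$ has rank at least $\#\sC/k$;
\item $\dim V(\sC)\geq\#\sC/2k$;
\item $\dim V_{F'}(\sC)\geq\#\sC/4k$ for every extension $F'\subset\C$ of $F$ with $[F':F]\leq D$.
\end{enumerate}
\end{Thm}

\begin{Eg}
The map $z^2+1$ has $k=1$ and no periodic point in $\R$. A cycle of odd period $n>1$ is therefore distinct from its complex conjugate, which has the same exponent. Hence $\dim V(\sC_n)=\frac12\#\sC_n$ for all large odd $n$, and equality holds in (2).
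\end{Eg}

The arithmetic input of Theorem \ref{thmnonpcf} is the following finiteness statement.

\begin{Thm}\label{thmunit}
Let $f$ be defined over a number field $K$, and let $S$ be a finite set of places of $K$ containing the archimedean ones. If $f$ is not PCF, then $\rho(c)$ is an $S$-unit for only finitely many cycles $c$.
\end{Thm}

\subsection{Motivations and previous results}
\subsubsection{The rank of the group of multipliers}
Levy and Tucker asked whether the nonzero multipliers of a non-exceptional map generate a group of infinite rank. Ji, Xie and Zhang \cite[Theorem 1.4]{JXZ} answered this by proving that the span of all finite characteristic exponents has infinite dimension. Their theorem gives no rate of growth, and it does not prevent infinitely many exponents from lying in one finite-dimensional space. Theorem \ref{thmgrowth} gives the rate for every non-exceptional map. Theorem \ref{thmnonpcf} excludes the second possibility for every non-PCF map.

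\subsubsection{Fields containing the lengths}
Milnor's conjecture on maps with integer multipliers \cite{Mil} was proved by Ji and Xie \cite{JX}. It was extended to multipliers in a number field by Huguin \cite{Hug}, and to powers of lengths in \cite[Theorem 1.5]{JXZ}. The strongest result of this type known to us is due to G.-R. Zhang \cite[Theorem A]{Zh}: if $f$ is not exceptional, $F$ is finitely generated and $D\geq1$, then infinitely many cycles satisfy
\begin{equation}\label{eqzhang}
[F(|\rho(c)|^m):F]>D\quad\text{for all }m\geq1.
\end{equation}
Theorem \ref{thmgrowth} is a quantitative form of the case $D=1$. For non-PCF maps and every $D$, Corollary \ref{corfinite} below replaces ``infinitely many'' by ``all but finitely many''.

\subsubsection{Integral periodic points}
Ih's conjecture (see \cite{BIR}) predicts that only finitely many preperiodic points are $S$-integral relative to a non-preperiodic point $o$. Petsche \cite{Pet} proved it when $o$ lies in the Fatou set at every place. Theorem \ref{thmunit} amounts to the case of whole cycles and a critical point $o$, with no hypothesis on the position of $o$.

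\begin{Rem}
For PCF maps our results are less complete. We do not know whether $\dim V(\sC_n)$ has order $d^n/n$, or whether a non-exceptional PCF map can have infinitely many exponents in a finite-dimensional space. Nor do we recover the case $D>1$ of Zhang's theorem for these maps.
\end{Rem}

\subsection{Sketch of the proofs}
In \S\ref{secenergy} we put weights into the energy estimate of Favre and Rivera-Letelier \cite{FRL}. This gives an inequality of large sieve type for Galois conjugates of preperiodic points.

PCF maps are treated in \S\ref{secpcf}. We view the logarithm of a length as a function on the Galois group, so that the dimension to be estimated is at least the rank of a Gram matrix. The large sieve bounds the eigenvalues of this matrix by a power of $n$. Zdunik's theorem on the variance of $\log\|df\|$ \cite{Zd} makes its trace exponentially large. The idea of combining Zdunik's work with arithmetic equidistribution is Huguin's \cite{Hug}.

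For non-PCF maps we use finite places, as in \cite[\S6]{JXZ}. Apart from finitely many cycles, a good prime divides at most $k$ multipliers. So it suffices to show that almost every multiplier is divisible by a good prime, which is Theorem \ref{thmunit}. In \S\ref{secunit} the energy estimate shows that a cycle with $S$-unit multiplier has a bounded number of Galois conjugates. In \S\ref{secgalois} we show that such cycles are finite in number. For this we adapt the method of Ferraguti and Pagano \cite{FP} for points in the maximal abelian extension of a fixed number field; see also Ji, Song and Xie \cite{JSX}. Here the base field varies with the cycle, and we conclude with a computation of ramification divisors instead of the classification of invariant curves. A specialization argument in \S\ref{secproof} completes the proofs.

\subsection{Applications}
\begin{Cor}\label{corfinite}
Suppose that $f$ is not PCF.
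\begin{enumerate}
\item There is a constant $C$ such that, for every finite-dimensional $\Q$-subspace $W\subset\R$, at most $2k(f)\dim W+C$ cycles have their exponent in $W$.
\item For every finitely generated field $F\subset\C$ and every $D\geq1$, all but finitely many cycles satisfy \eqref{eqzhang}.
\end{enumerate}
\end{Cor}

\begin{Cor}\label{coruni}
Let $f(z)=z^d+a$, where $a\in\C$ and the orbit of $0$ is infinite. After finitely many cycles are removed, the multipliers of the remaining cycles form a multiplicatively independent family.
\end{Cor}

\section{A weighted energy inequality}\label{secenergy}
In this section $f$ is defined over a number field $K\subset\Qb\subset\C$. Let $\Gamma=\Gal(\Qb/K)$, with Haar probability measure $d\sigma$. Let $S$ be a finite set of places of $K$ containing the archimedean places and those of bad reduction. The letter $C$ denotes positive constants depending only on $f$, $K$ and $S$.

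\subsection{Green functions}
For each place $v$, fix an embedding $\Qb\hookrightarrow\C_v$ over $K$ and put $n_v=[K_v:\Q_v]/[K:\Q]$. At the place $v_0$ defined by $K\subset\C$ we use the inclusion. The chordal metric is
$$[x,y]_v=\frac{|\bx\wedge\by|_v}{\|\bx\|_v\|\by\|_v}.$$
Here $\bx,\by$ are homogeneous coordinates, and the norm is Euclidean if $v$ is archimedean and the maximum norm otherwise.

Let $\hat h$ be the canonical height of $f$, let $\mu_v$ be its canonical measure at $v$, and let $G_v$ be the Arakelov--Green function, normalized by $\int G_v(x,\cdot)\,d\mu_v=0$. At finite places these objects live on the Berkovich line. We use the following standard facts; see \cite[Chapter 10]{BR} and \cite[\S\S2, 4, 6]{FRL}.
\begin{enumerate}
\item[(G1)] We have $G_v(x,y)=-\log[x,y]_v+\gamma_v(x)+\gamma_v(y)$, where $\gamma_v$ is continuous and $\gamma_v=0$ for $v\notin S$. There is $\alpha\in(0,1]$ such that every $\gamma_v$ is $\alpha$-H\"older on $\P^1(\C_v)$.
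\item[(G2)] For distinct $x,y\in\P^1(\Qb)$,
$$\sum_vn_v\int_\Gamma G_v(\sigma x,\sigma y)\,d\sigma=\hat h(x)+\hat h(y).$$
\item[(G3)] If $\nu$ is a real linear combination of probability measures with continuous potentials, then $\iint G_v\,d\nu\,d\nu\geq0$. At $v_0$ this number is a fixed multiple of the Dirichlet integral of a potential of $\nu-\nu(\P^1)\mu_{v_0}$.
\end{enumerate}

Let $0<\eps\leq1/2$ and $x\in\P^1(\C_v)$. If $v$ is archimedean, let $m_{x,\eps}$ be the uniform probability measure on the circle $[\cdot,x]_v=\eps$. Otherwise let it be the Dirac mass at the Berkovich point of the disc $[\cdot,x]_v\leq\eps$. Set
$$G_{v,\eps}(x,y):=\iint G_v\,dm_{x,\eps}\,dm_{y,\eps}.$$
By (G3), this kernel is positive semidefinite.

\begin{Lem}\label{lemreg}
For $v\in S$ we have $G_{v,\eps}(x,x)\leq\log(1/\eps)+C$ and, for $x\neq y$,
$$\log^+\frac{\eps}{[x,y]_v}-C\eps^\alpha\leq G_v(x,y)-G_{v,\eps}(x,y)\leq\log\Big(1+\frac{\eps}{[x,y]_v}\Big)+C\eps^\alpha.$$
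\end{Lem}
\begin{proof}
By (G1), $\int\gamma_v\,dm_{x,\eps}=\gamma_v(x)+O(\eps^\alpha)$. It is therefore enough to show that $I:=\iint-\log[\cdot,\cdot]_v\,dm_{x,\eps}\,dm_{y,\eps}$ satisfies
$$-\log([x,y]_v+\eps)-C\eps^2\leq I\leq-\log\max\{[x,y]_v,\eps\}+C\eps^2.$$
At a finite place, $I=-\log\max\{[x,y]_v,\eps\}$. At an archimedean place, rotate $x$ to $0$. Jensen's formula gives
$$\int-\log[z,z']_v\,dm_{x,\eps}(z)=-\log\max\{[x,z']_v,\eps\}+O(\eps^2).$$
Integrate this against $m_{y,\eps}$. The lower bound follows from $[x,z']_v\leq[x,y]_v+\eps$. For the upper bound, note that the integral of $-\log\max\{[x,z']_v,\eps\}$ is at most $-\log\eps$ and at most $\int-\log[x,z']_v\,dm_{y,\eps}(z')$, and apply the same formula again.
\end{proof}

\subsection{The large sieve for preperiodic points}
Let $Z\subset\P^1(\Qb)$ be a set of $N\geq1$ preperiodic points. We do not assume that it is $\Gamma$-invariant.

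\begin{Prop}\label{propenergy}
Let $a_x\geq0$ for $x\in Z$, and let $0<\eps\leq(2N)^{-1/\alpha}$. For every $v\in S$, both
$$\int_\Gamma\sum_{x,y}a_xa_yG_{v,\eps}(\sigma x,\sigma y)\,d\sigma\quad\text{and}\quad\int_\Gamma\sum_{x\neq y}a_xa_y\log^+\frac{\eps}{[\sigma x,\sigma y]_v}\,d\sigma$$
are at most $C\log(1/\eps)\sum_xa_x^2$.
\end{Prop}
\begin{proof}
Let $I_v$ be the sum of the two integrals. Both are nonnegative. Since $G_v\geq0$ for $v\notin S$, (G2) gives
$$\sum_{v\in S}n_v\int_\Gamma G_v(\sigma x,\sigma y)\,d\sigma\leq0\qquad(x\neq y\in Z).$$
Multiply by $a_xa_y$, sum over $x\neq y$, and apply Lemma \ref{lemreg}. This yields
$$\sum_{v\in S}n_vI_v\leq C\log(1/\eps)\sum a_x^2+C\eps^\alpha\Big(\sum a_x\Big)^2.$$
Finally, $\eps^\alpha(\sum a_x)^2\leq N\eps^\alpha\sum a_x^2\leq\sum a_x^2$.
\end{proof}

Write $\mu=\mu_{v_0}$ for the measure of maximal entropy of $f$ on $\P^1(\C)$. For a real Lipschitz function $\psi$ on $\P^1(\C)$, let $\sD(\psi)=\int|\nabla\psi|^2$ be its Dirichlet integral.

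\begin{Cor}\label{corsieve}
For all real numbers $(a_x)_{x\in Z}$,
\begin{multline*}
\int_\Gamma\Big|\sum_{x}a_x\Big(\psi(\sigma x)-\int\psi\,d\mu\Big)\Big|^2d\sigma\\
\leq C\,(1+\sD(\psi))\log\big(2N(1+\Lip\,\psi)\big)\sum_xa_x^2.
\end{multline*}
\end{Cor}
\begin{proof}
Separating positive and negative coefficients, we may assume that $a_x\geq0$. Take $\eps=(2N(1+\Lip\,\psi))^{-1/\alpha}$. By (G3) and the Cauchy--Schwarz inequality for the Dirichlet form,
$$\Big|\sum_xa_x\int\psi\,d(m_{\sigma x,\eps}-\mu)\Big|^2\leq C\,\sD(\psi)\sum_{x,y}a_xa_yG_{v_0,\eps}(\sigma x,\sigma y).$$
Replacing $m_{\sigma x,\eps}$ by $\delta_{\sigma x}$ changes the sum on the left by at most $\eps\,\Lip(\psi)\sum a_x\leq(\sum a_x^2)^{1/2}$. Integrate over $\Gamma$ and apply Proposition \ref{propenergy}.
\end{proof}

\subsection{Distance from cycles to critical points}
\begin{Lem}\label{lemdist}
There is $A\geq1$ such that $f$ is $e^A$-Lipschitz at every $v\in S$, and all but finitely many cycles $c$ satisfy
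$$[\sigma x,o]_v\geq e^{-A\#c}$$
for all $v\in S$, $\sigma\in\Gamma$, $x\in c$ and all critical points $o$.
\end{Lem}
\begin{proof}
Let $\mathbf f$ be a homogeneous lift of $f$, and write $\mathbf f(\bx)\wedge\mathbf f(\by)=(\bx\wedge\by)W(\bx,\by)$. The polynomial $W(\bx,\bx)$ vanishes at the critical points, and $\|\mathbf f\|_v$ is bounded below on unit vectors. Hence there is $\beta\geq2$ such that, for $v\in S$, the map $f$ is $\beta$-Lipschitz, and is $\beta r$-Lipschitz on each closed ball of radius $r$ about a critical point.

Suppose that $x$ has period $n$ and $r:=[x,o]_v<(2\beta^n)^{-1}$. If $[z,x]_v\leq r$, then $[f^n(z),x]_v\leq2r\beta^n[z,x]_v$, with $2r\beta^n<1$. So the orbit of $o$ converges $v$-adically to the cycle of $x$. For each pair $(v,o)$ this happens for at most one cycle. Exclude these cycles and their conjugates, and take $e^A=2\beta$.
\end{proof}

\section{Proof of Theorem \ref{thmgrowth} for maps defined over $\Qb$}\label{secpcf}
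Let $f$ be a non-exceptional map defined over $\Qb$, and let $\tau$ denote complex conjugation. We prove the bound $\kappa d^n/n^6$. Enlarging $F$, we may assume that $\tau(F)=F$. The field $F\cap\Qb$ is a number field. Choose a number field $K=\tau(K)$ containing it, over which $f$ is defined. We keep the notation of \S\ref{secenergy} and assume that $n$ is large.

\subsection{The variance of the lengths}
Let $\sL_f=\int\log\|df\|\,d\mu$ be the Lyapunov exponent, where the norm is spherical. Put
$$g:=\log\|df\|-\sL_f,\qquad b(j):=\int g\cdot(g\circ f^j)\,d\mu.$$

\begin{Thm}[Przytycki--Urba\'nski--Zdunik \cite{PUZ}, Zdunik \cite{Zd}]\label{thmzd}
The series $\varsigma^2:=b(0)+2\sum_{j\geq1}b(j)$ converges absolutely. If $f$ is not exceptional, then $\varsigma^2>0$.
\end{Thm}

More precisely, the series converges and vanishes only if $g=u\circ f-u$ for some $u\in L^2(\mu)$; see also \cite[\S1.6]{DS}. Zdunik shows that this equation forces $f$ to be PCF with parabolic orbifold.

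For $c\in\sC_n$ set
$$X(c):=\log|\rho(c)|-n\sL_f=\sum_{x\in c}g(x).$$
Let $P_n$ be the set of points of exact period $n$. Write $N=\#P_n\sim d^n$ and $M_n=\#\sC_n=N/n$.

We have $g=\sum_o\log[\cdot,o]+g_*$, where $o$ runs over the critical points with multiplicity and $g_*$ is smooth. Take $A$ as in Lemma \ref{lemdist}, so large that $e^{\alpha A}\geq d$. Define
$$g_n:=\sum_o\log\max\{[\cdot,o],e^{-An}\}+g_*.$$
Then $g_n=g$ on $P_n$. Since $\mu$ has $\alpha$-H\"older potentials, it gives mass $O(r^\alpha)$ to a ball of radius $r$. Direct computation now gives
\begin{equation}\label{eqgn}
\begin{gathered}
\sup|g_n|\leq Cn,\qquad\sD(g_n)\leq Cn,\qquad\Lip\,g_n\leq Ce^{An},\\
\|g_n-g\|^2_{L^2(\mu)}\leq Cd^{-n}.
\end{gathered}
\end{equation}
In particular $|X(c)|\leq Cn^2$. This can be improved on average, which is all we need; but a pointwise bound is also available. Indeed $X(c)\leq Cn$ because $\|df\|$ is bounded, and $X(c)\geq-n\sL_f$ because every cycle of large period is repelling. Thus
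\begin{equation}\label{eqsup}
|X(c)|\leq Cn\qquad(c\in\sC_n).
\end{equation}

\begin{Prop}\label{propvar}
We have $\sum_{c\in\sC_n}X(c)^2=(\varsigma^2+o(1))\,nM_n$.
\end{Prop}
\begin{proof}
Put $b_n(j)=N^{-1}\sum_{x\in P_n}g(x)g(f^j(x))$. Then
$$\sum_{c\in\sC_n}X(c)^2=N\sum_{j=0}^{n-1}b_n(j),\qquad b_n(j)=b_n(n-j).$$
Let $0\leq j\leq n/2$ and $\psi=g_n\cdot(g_n\circ f^j)$. By conformal invariance, $\sD(g_n\circ f^j)=d^j\sD(g_n)$. So \eqref{eqgn} gives $\sD(\psi)\leq Cn^3d^{n/2}$ and $\Lip\,\psi\leq e^{Cn}$. Apply Corollary \ref{corsieve} to the $\Gamma$-invariant set $P_n$, with $a_x=1/N$. We get
$$\Big|b_n(j)-\int\psi\,d\mu\Big|\leq Cn^2d^{-n/4}.$$
Moreover $|\int\psi\,d\mu-b(j)|\leq Cd^{-n/2}$, by \eqref{eqgn} and the invariance of $\mu$. Summing over $j$ and using Theorem \ref{thmzd} proves the proposition.
\end{proof}

For the rate of equidistribution of $P_n$, compare \cite{FRL,GV}. Finer statistics of the lengths are known for hyperbolic maps \cite{SS}.

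\subsection{Lengths as functions on the Galois group}
The map $\sigma\mapsto\sigma^\tau:=\tau\sigma\tau$ is an automorphism of $\Gamma$. For $c\in\sC_n$, define elements of $L^2(\Gamma)$ by
$$u_c(\sigma):=X(\sigma c),\qquad u'_c(\sigma):=X(\sigma^\tau c),\qquad U_c:=u_c+u'_c.$$
Since $|\rho(c)|^2=\rho(c)\tau(\rho(c))$ and $|\sigma\tau(\rho(c))|=|\rho(\sigma^\tau c)|$, we have
\begin{equation}\label{eqU}
U_c(\sigma)=\log\big|\sigma(|\rho(c)|^2)\big|-2n\sL_f.
\end{equation}

Given real numbers $(a_c)$, apply Corollary \ref{corsieve} to $Z=P_n$ and $\psi=g_n$, with $a_x=a_c$ for $x\in c$. Here $\sum a_x^2=n\sum a_c^2$, and $N(\int g_n\,d\mu)^2\leq C$ by \eqref{eqgn}. We obtain
\begin{equation}\label{eqbessel}
\Big\|\sum a_cu'_c\Big\|^2=\Big\|\sum a_cu_c\Big\|^2\leq B\sum a_c^2,\qquad B:=C_0n^3,
\end{equation}
for a constant $C_0$.

Proposition \ref{propvar} shows that the $u_c$ are large on average. The next lemma limits the cancellation between $u_c$ and $u_c'$.

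\begin{Lem}\label{lemtrace}
We have $\sum_{c\in\sC_n}\|U_c\|^2\geq M_n/(Cn^2)$.
\end{Lem}
\begin{proof}
Put $\theta=\varsigma^2/4$ and $\eta=\theta^2n^2/B$. For large $n$ we have $\eta\leq\theta n/4$ and $\sum X(c)^2\geq3\theta nM_n$.

The set $\sC'=\{c:\|u_c\|^2<\theta n\}$ is $\Gamma$-invariant. Hence
$$\sum_{c\in\sC'}X(c)^2=\sum_{c\in\sC'}\|u_c\|^2\leq\theta nM_n.$$
Next consider
$$\sR:=\{(c,c')\in\sC_n^2:c\notin\sC',\ \|u_c+u'_{c'}\|^2\leq\eta\}.$$
Fix $c\notin\sC'$, and let $s$ be the number of $c'$ with $(c,c')\in\sR$. The sum of the corresponding $u'_{c'}$ has norm at least $s(\|u_c\|-\sqrt\eta)\geq s\sqrt{\theta n}/2$. By \eqref{eqbessel} its norm is at most $\sqrt{Bs}$. So $s\leq4B/(\theta n)$, and $\eta\,\#\sR\leq4\theta nM_n$.

By translation invariance of Haar measure, $\sR$ is stable under the action $(c,c')\mapsto(\sigma c,\sigma^\tau c')$ of $\Gamma$. Averaging over this action gives
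$$\sum_{(c,c)\in\sR}4X(c)^2\leq\sum_{(c,c')\in\sR}(X(c)+X(c'))^2=\sum_{(c,c')\in\sR}\|u_c+u'_{c'}\|^2\leq4\theta nM_n.$$

The cycles with $c\notin\sC'$ and $(c,c)\notin\sR$ therefore contribute at least $\theta nM_n$ to $\sum X(c)^2$. By \eqref{eqsup} there are at least $M_n/(Cn)$ of them. Each satisfies $\|U_c\|^2>\eta=\theta^2/(C_0n)$.
\end{proof}

\subsection{End of the proof}
By \eqref{eqbessel}, the eigenvalues of the Gram matrix of $(U_c)_{c\in\sC_n}$ lie in $[0,4B]$. Lemma \ref{lemtrace} bounds its trace from below. Hence
$$\dim_\R{\rm span}_\R\{U_c:c\in\sC_n\}\geq\frac{M_n}{Cn^5}.$$

Choose $c_1,\dots,c_r\in\sC_n$ whose exponents give a basis of $V_F(\sC_n)$. For every $c\in\sC_n$ there are integers $m\geq1,m_1,\dots,m_r$ and an element $a\in F^*$ such that
$$|\rho(c)|^{2m}=|a|^2\prod_i|\rho(c_i)|^{2m_i}.$$
The number $|a|^2$ lies in $F$ and is algebraic, so it lies in $K$. By \eqref{eqU}, $mU_c-\sum m_iU_{c_i}$ is constant. Thus $r+1\geq M_n/(Cn^5)$. As $M_n\sim d^n/n$, this is the required bound.\qed

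\section{Galois orbits of cycles}\label{secgalois}
This section is devoted to the following result.

\begin{Thm}\label{thmgalois}
Let $f$ be a non-PCF map defined over a number field $K$, and let $M\geq1$. Only finitely many cycles of $f$ have at most $M$ conjugates under $\Gal(\Qb/K)$.
\end{Thm}

A conjugate of a cycle means its image as a set. The construction in \S\ref{secpairs} and the double use of equidistribution in \S\ref{seccurve} follow \cite{FP}.

\subsection{Preliminaries}
Let $o$ be a non-preperiodic critical point. Enlarging $K$ does not increase the number of conjugates, so we may assume that $o\in\P^1(K)$. By \cite[Lemma 4.1]{BGKT}, there are infinitely many finite places at which the reduction of $o$ is periodic. Fix such a place $v$, and denote reduction by a tilde. We may require that:
\begin{itemize}
\item $f$ has good reduction at $v$, and the residue characteristic $p$ exceeds $d$;
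\item the points $\wt o$, $\wt f(\wt o)$, $\wt f^2(\wt o)$ are distinct.
\end{itemize}
Fix an embedding $\Qb\hookrightarrow\C_v$. For a multihomogeneous form $H$ on $(\P^1)^r$ with $v$-integral coefficients, let $\|H\|(z)$ be its absolute value at coordinates of norm one.

\begin{Lem}\label{lemyuan}
Let $\varphi$ be a rational map of degree at least $2$ over a number field $K'$, with good reduction at the place induced by $\Qb\hookrightarrow\C_v$. Let $(z_i)$ be a generic sequence in $(\P^1)^r(\Qb)$ with $\varphi$-preperiodic coordinates. If $\wt H\neq0$ and $\lambda<1$, then the proportion of the $K'$-conjugates of $z_i$ satisfying $\|H\|\leq\lambda$ tends to $0$.
\end{Lem}
\begin{proof}
By Yuan's theorem \cite[Theorem 3.1]{Yuan}, the Galois orbits equidistribute to the canonical measure. Here this is the Dirac mass at the Gauss point of $(\P^1)^r$. The function $\|H\|$ is continuous on the Berkovich space and equals $1$ at that point.
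\end{proof}

The next congruence goes back to Amoroso and Zannier \cite{AZ}.

\begin{Lem}\label{lemaz}
Let $L$ be a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F_q$, and let $L'/L$ be a finite abelian extension. There are $\theta\in\Gal(L'/L)$ and $Q\in\{1,q\}$, with $\theta\neq1$ if $Q=1$, such that
$$[\theta x,x^Q]\leq|\varpi|^{1/q}\qquad\text{for all }x\in\P^1(L').$$
\end{Lem}
\begin{proof}
Using the coordinate $z$ or $1/z$, we only need to treat integral $x$. If $L'/L$ is unramified, take the Frobenius automorphism and $Q=q$.

Otherwise let $e>1$ be the ramification index, and let $I_t$, with $t\geq0$, be the last nontrivial ramification group in the lower numbering. By local class field theory, $\#I_t\leq q$ \cite[Chapter XV, \S2]{Ser}. If $t=0$, this says that $e\leq q$. If $t>0$, let $t'$ be the preceding break, with $t'=0$ if there is none. By the Hasse--Arf theorem, $(t-t')\#I_t/e$ is a positive integer. In both cases $t+1\geq e/q$. Any $\theta\in I_t\setminus\{1\}$ satisfies $|\theta x-x|\leq|\varpi|^{(t+1)/e}$, so we can take $Q=1$.
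\end{proof}

\subsection{Pairs of conjugate points}\label{secpairs}
Suppose that infinitely many cycles have at most $M$ conjugates. Let $L$ be the compositum of the finitely many extensions of $K_v$ of degree at most $M$. For each of these cycles $c$, the absolute Galois group of $L$ preserves $c$. It commutes with $f$, so it acts on $c$ by iterates of $f$. Thus $L(c)/L$ is abelian, and is generated by any one point of $c$.

Lemma \ref{lemaz} provides an element $\theta_c$ and an exponent $Q$. We keep an infinite family of cycles for which $Q$ is the same, and set
$$T:=\bigcup_c\{(x,\theta_cx):x\in c\}\subset\P^1\times\P^1.$$
Put $H(\bx,\by)=x_0^Qy_1-x_1^Qy_0$ and $\lambda=|\varpi|^{1/q}<1$. The set $T$ has the following properties.
\begin{enumerate}
\item[(a)] It is infinite, $(f\times f)(T)=T$, and both projections are injective on $T$.
\item[(b)] We have $\|H\|\leq\lambda$ on $T$. If $Q=1$, then $T$ does not meet the diagonal.
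\item[(c)] For $z\in T$ and any finite extension $K'/K$, the set of $\sigma\in\Gal(\Qb/K')$ with $\sigma z\in T$ has measure at least $1/M$.
\end{enumerate}
For (c), note that the stabilizer of $c$ has index at most $M$. It preserves the graph of $\theta_c$ on $c$, because $\theta_c$ acts there as an iterate of $f$.

\subsection{An invariant curve}\label{seccurve}
A Zariski-dense set of $\Qb$-points contains a generic sequence. So (b), (c) and Lemma \ref{lemyuan} show that $T$ is not Zariski dense. By (a), its closure has an irreducible component $Y$ which is a curve, dominates both factors, and is fixed by $h\times h$ for some iterate $h=f^m$.

Let $\pi_1,\pi_2$ be the projections from the normalization of $Y$ to $\P^1$. Let $\varphi$ be the lift of $h\times h$ to the normalization. Then
$$\pi_j\circ\varphi=h\circ\pi_j\quad(j=1,2),\qquad\deg\varphi=d^m.$$
If $Q=1$, then $\pi_1\neq\pi_2$ by (b).

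Since $\deg\varphi\geq2$, the genus of the normalization is at most $1$. In genus $1$ the map $\varphi$ would be \'etale. The critical values of all iterates of $h$ would then be critical values of $\pi_1$, and $f$ would be PCF. So the normalization is $\P^1$.

Let $\zeta$ be the Gauss point of the Berkovich line. Recall that a nonconstant rational map has good reduction if and only if the preimage of $\zeta$ is $\{\zeta\}$. In degree at least $2$, its Julia set is then $\{\zeta\}$ \cite[Chapter 10]{BR}.

The finite set $\pi_j^{-1}(\zeta)$ consists of points of type II and is totally invariant under $\varphi$. Each of its points is thus totally invariant under an iterate of $\varphi$, and so constitutes the whole Julia set of $\varphi$. It follows that $\pi_1^{-1}(\zeta)=\pi_2^{-1}(\zeta)$ is a single point. Choose a coordinate over $\Qb$ in which this point is $\zeta$. Then $\varphi,\pi_1,\pi_2$ have good reduction, and they are defined over a finite extension $K'$ of $K$. Let $\Pi_j$ be a homogeneous lift of $\pi_j$ with integral coefficients and unit resultant.

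The preimage of $T$ under $(\pi_1,\pi_2)$ is an infinite set of $\varphi$-preperiodic points. By (b) and (c), at least a proportion $1/M$ of the $K'$-conjugates of each of them satisfy $\|H(\Pi_1,\Pi_2)\|\leq\lambda$. Lemma \ref{lemyuan} with $r=1$ shows that $H(\Pi_1,\Pi_2)$ reduces to zero. In other words,
\begin{equation}\label{eqfrob}
\wt\pi_2=(\wt\pi_1)^Q.
\end{equation}

\subsection{Proof of Theorem \ref{thmgalois}}
Write $R_\phi$ for the ramification divisor of a separable map $\phi$, and $e_\phi(t)$ for the local degree of any nonconstant map $\phi$ at $t$. Divisors on $\P^1_{\C_v}$ can be reduced point by point, and reduction commutes with pullback by maps of good reduction. Since $p>d$, the maps $\wt f$ and $\wt h$ are separable and tame. Therefore $R_h$ reduces to
$$R_{\wt h}=\sum_x(e_{\wt h}(x)-1)[x].$$

\textbf{Claim.} There is a $\Q$-divisor $\Theta$ on $\P^1_{\overline\F_p}$ such that
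\begin{equation}\label{eqdiv}
\wt\varphi^*\Theta-\Theta=\wt\pi_1^*R_{\wt h}.
\end{equation}

Suppose first that $Q=q$. The chain rule gives
$$R_\varphi+\varphi^*R_{\pi_j}=R_{\pi_j}+\pi_j^*R_h\qquad(j=1,2).$$
Since $R_{\wt h}$ is defined over $\F_q$, \eqref{eqfrob} gives $\wt\pi_2^*R_{\wt h}=q\,\wt\pi_1^*R_{\wt h}$. Subtracting the two identities, we see that the reduction of $(R_{\pi_2}-R_{\pi_1})/(q-1)$ satisfies \eqref{eqdiv}.

Suppose now that $Q=1$. Let $\Theta_0$ be the divisor of the nonzero form $\Pi_1\wedge\Pi_2$. Take an integral lift $\mathbf h$ of $h$ with unit resultant, and write $\mathbf h(\bx)\wedge\mathbf h(\by)=(\bx\wedge\by)W(\bx,\by)$. Then
$$\varphi^*\Theta_0=\Theta_0+{\rm div}\,W(\Pi_1,\Pi_2).$$
The form $\wt W(\bx,\bx)$ is nonzero, with divisor $R_{\wt h}$. By \eqref{eqfrob}, the reduction of $W(\Pi_1,\Pi_2)$ is a nonzero form with divisor $\wt\pi_1^*R_{\wt h}$. So the reduction of $\Theta_0$ satisfies \eqref{eqdiv}. The claim is proved.

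\medskip
Let $\Theta(t)$ be the coefficient of $\Theta$ at $t$, and put $\omega(t)=e_{\wt\pi_1}(t)-\Theta(t)$. Then $\omega>0$ outside a finite set. Equation \eqref{eqdiv} and the multiplicativity of local degrees read
\begin{align*}
e_{\wt\varphi}(t)\,\Theta(\wt\varphi(t))&=\Theta(t)+e_{\wt\pi_1}(t)\big(e_{\wt h}(\wt\pi_1(t))-1\big),\\
e_{\wt\varphi}(t)\,e_{\wt\pi_1}(\wt\varphi(t))&=e_{\wt\pi_1}(t)\,e_{\wt h}(\wt\pi_1(t)).
\end{align*}
Subtracting, we obtain
\begin{equation}\label{eqomega}
\omega(t)=e_{\wt\varphi}(t)\,\omega(\wt\varphi(t)).
\end{equation}

The finite set $\wt\pi_1^{-1}(\wt o)$ is mapped into itself by an iterate of $\wt\varphi$. It therefore contains a point $t_0$ with $\wt\varphi^j(t_0)=t_0$ for some $j\geq3$. Since $\wt o$ is critical,
$$e_{\wt\varphi^j}(t_0)=e_{\wt h^j}(\wt o)>1.$$
By \eqref{eqomega}, $\omega$ vanishes at $t_0$, and hence on the whole backward orbit of $t_0$. So this backward orbit is finite, and $\wt\varphi$ is totally ramified at each of its points. It follows that $e_{\wt h^j}(\wt o)=d^{mj}$. Thus $\wt f$ has local degree $d$ at the three distinct points $\wt o$, $\wt f(\wt o)$, $\wt f^2(\wt o)$. This contradicts $\deg R_{\wt f}=2d-2$.\qed

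\section{Multipliers at finite places}\label{secunit}
In this section $f$ is defined over a number field $K$.

\subsection{Cycles attracting at a good place}
Call a cycle \emph{postcritical} if it meets the forward orbit of a critical point. Such cycles form a finite $\Gal(\Qb/K)$-invariant set, which contains all cycles with multiplier $0$.

\begin{Lem}\label{lemsparse}
Let $w$ be an additive valuation of $\Qb$, of residue characteristic $p>d$, at which $f$ has good reduction. Every cycle $c$ satisfies $w(\rho(c))\geq0$. The inequality is strict if and only if a point of $c$ has the same reduction as a critical point. At most $k(f)$ non-postcritical cycles satisfy $w(\rho(c))>0$.
\end{Lem}
\begin{proof}
Let $x\in c$ have period $n$. The multiplier is integral and reduces to $(\wt f^n)'(\wt x)$. As $\wt f$ is separable, its critical points are the reductions of those of $f$. The first two assertions follow from the chain rule.

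Suppose that $w(\rho(c))>0$, and let $x\in c$ have the same reduction as a critical point $o$. In a coordinate centered at $x$, the map $f^n$ is given on the residue disc of $x$ by a series $\rho(c)z+a_2z^2+\cdots$ with integral coefficients. So the orbit of $o$ converges $w$-adically to $c$. If $c$ is not postcritical, then $o$ is not preperiodic. Points in one grand orbit cannot converge to different cycles, and the bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{thmunit}}
Enlarging $K$ and $S$, we may assume that a non-preperiodic critical point $o$ is $K$-rational, and that $S$ contains the places of bad reduction and those of residue characteristic at most $d$. We use the notation of \S\ref{secenergy}.

Let $c$ be a cycle of period $n$ which satisfies the conclusion of Lemma \ref{lemdist} and whose multiplier is an $S$-unit. Let $M$ be its number of conjugates, let $Z$ be their union, and put $N=\#Z=nM$. By Theorem \ref{thmgalois}, it suffices to bound $M$ independently of $c$.

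By Lemma \ref{lemsparse}, $[y,o]_v=1$ for all $y\in Z$ and $v\notin S$. So (G1) and (G2) give
\begin{equation}\label{eqheight}
N\hat h(o)=\sum_{v\in S}n_v\sum_{y\in Z}G_v(y,o).
\end{equation}
Fix $v\in S$, and put $\eps=(2N)^{-1/\alpha}$ and $\delta=\eps^2/2$. Since $Z$ is $\Gamma$-invariant, Proposition \ref{propenergy} with all weights equal to $1$ gives
\begin{equation}\label{eqE}
\sum_{y,y'\in Z}G_{v,\delta}(y,y')\leq E,\qquad\sum_{y\neq y'\in Z}\log^+\frac{\eps}{[y,y']_v}\leq E,
\end{equation}
where $E=CN\log(2N)\geq1$.

Set $t(y)=\log^+\big(\eps/(2[y,o]_v)\big)$. Then $\log(1+\delta/[y,o]_v)\leq t(y)+\eps$. We apply Lemma \ref{lemreg}, and then the Cauchy--Schwarz inequality for the kernel $G_{v,\delta}$:
\begin{equation}\label{eqsplit}
\begin{aligned}
\sum_yG_v(y,o)&\leq\sum_yG_{v,\delta}(y,o)+\sum_yt(y)+C\\
&\leq CN^{1/2}\log(2N)+\sum_yt(y).
\end{aligned}
\end{equation}

Number the points of $Z$ so that the values $t_i=t(y_i)$ are non-increasing. Lemma \ref{lemdist} gives $t_1\leq An$. If $i<j$ and $t_j>0$, then $[y_i,y_j]_v\leq\eps e^{-t_j}$. Hence \eqref{eqE} implies
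\begin{equation}\label{eqtail}
\sum_j(j-1)t_j\leq E.
\end{equation}

We now use the dynamics to bound $t_2$. Suppose that $N\geq2$ and $t_2>0$. The integers $j$ with $0\leq j\leq t_2/2A$ are smaller than $n$. So the corresponding pairs $(f^j(y_1),f^j(y_2))$ are distinct, and each consists of two distinct points of $Z$. Since $f$ is $e^A$-Lipschitz, these two points are at distance at most $\eps e^{-t_2/2}$. By \eqref{eqE}, we get $t_2^2/4A\leq E$.

Take $J=\lceil E^{1/4}\rceil$. Bounding $t_j$ by $t_2$ for $2\leq j\leq J+1$, and using \eqref{eqtail} for larger $j$, we obtain
$$\sum_jt_j\leq An+2J\sqrt{AE}+E/J\leq An+CE^{3/4}.$$
Together with \eqref{eqheight} and \eqref{eqsplit}, this gives
$$0<\hat h(o)\leq\frac CM+C\,\frac{\log(2N)}{N^{1/4}}.$$
Since $N\geq M$, the integer $M$ is bounded.\qed

\section{Proofs of Theorem \ref{thmnonpcf} and Theorem \ref{thmgrowth}}\label{secproof}
\subsection{Specialization}\label{secspec}
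Let $f$ be a non-PCF complex map, and let $\bar f$ be the map with conjugate coefficients. We may enlarge the field $F$ of Theorem \ref{thmnonpcf} so that it is stable under $\tau$ and contains the coefficients of $f$. Let $\overline F$ be its algebraic closure in $\C$.

\begin{Lem}\label{lemspec}
There is a valuation ring $R$ of $\overline F$, with residue map $s:R\to\Qb$, such that $K:=s(R\cap F)$ is a number field, and $f,\bar f$ reduce to non-PCF maps $f_1,f_2\in K(z)$ of degree $d$.
\end{Lem}
\begin{proof}
Choose a smooth finitely generated $\Q$-algebra $\sA$ with fraction field $F$, over which $f$ and $\bar f$ are morphisms of degree $d$. By Noether normalization, there is $D_0$ such that the closed points of degree at most $D_0$ are dense in $\Spec\sA$.

By \cite[Theorem 1.1]{BIJL}, the PCF maps of degree $d$ defined over number fields of degree at most $D_0$ are flexible Latt\`es maps or lie in finitely many conjugacy classes. They are therefore contained in a closed subset of the moduli space, defined over $\Q$, all of whose complex points are PCF. Its preimages in $\Spec\sA$ under the two families miss the generic point. So there is a closed point $b$ at which neither specialization is PCF.

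A regular system of parameters at $b$ defines a lexicographic valuation of $F$, centered at $b$, with the same residue field as $b$. Extend it to $\overline F$.
\end{proof}

Critical points of $f_1$ and $f_2$ are reductions of critical points of $f$ and $\bar f$, and orbit relations persist under reduction. Hence $k(f_j)\leq k$ for $j=1,2$.

For a cycle $c$ of $f$, let $c_1$ be the reduction of $c$ and let $c_2$ be the reduction of $\tau(c)$. They are cycles of $f_1$ and $f_2$. Call a cycle \emph{parabolic} if its multiplier is a root of unity; each $f_j$ has finitely many of these.

The fixed point divisor of $f^n$ reduces to that of $f_1^n$. In characteristic zero, the multiplicity of a periodic point $y$ as a fixed point of $f_1^n$ is bounded in $n$, and is at most $1$ unless $y$ is parabolic. So only finitely many periodic points of $f$ reduce to $y$. If $y$ is not parabolic there is exactly one, and by uniqueness it has the same period as $y$. The same holds for $\bar f$ and $f_2$.

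Consequently, the maps $c\mapsto c_j$ are finite-to-one. On the set of cycles for which neither $c_1$ nor $c_2$ is parabolic, they are injective and satisfy
\begin{equation}\label{eqspec}
s(\rho(c))=\rho(c_1),\qquad s(|\rho(c)|^2)=\rho(c_1)\rho(c_2)=:\ell_c.
\end{equation}

\subsection{Proof of Theorem \ref{thmnonpcf}}
We use a finite version of the triangular systems of \cite[\S5]{JXZ}.

\begin{Lem}\label{lemlin}
Let $(e_c)_{c\in\sC}$ be a finite family in a $\Q$-vector space. Suppose that for each $c$ there is a linear form $\phi_c$ which is nonzero on $e_c$ and is nonzero on $e_{c'}$ for at most $m$ indices $c'$. Then the family has rank at least $\#\sC/m$.
\end{Lem}
\begin{proof}
Choose an index $c$, delete all $c'$ with $\phi_c(e_{c'})\neq0$, and repeat with the remaining indices. At least $\#\sC/m$ indices are chosen. On these, the matrix $(\phi_c(e_{c'}))$ is triangular with nonzero diagonal.
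\end{proof}

Keep the notation of \S\ref{secspec}. Let $S$ consist of the archimedean places of $K$, those of residue characteristic at most $d$, and those where $f_1$ or $f_2$ has bad reduction. Let $\sE$ be the set of cycles $c$ such that, for $j=1$ or $j=2$, one of the following holds:
\begin{itemize}
\item $c_j$ is parabolic or postcritical;
\item $c_j$ has at most $2kD^2$ conjugates over $K$;
\item $\rho(c_j)$ is an $S$-unit.
\end{itemize}
This set is finite by Theorems \ref{thmgalois} and \ref{thmunit}.

Let $\sC$ be a finite set of cycles disjoint from $\sE$. For $c\in\sC$, the numbers $\rho(c)$ and $|\rho(c)|^2$ are units of $R$. So multiplicative relations among them pass to their reductions \eqref{eqspec}.

Let $w:\Qb^*\to\Q$ be a valuation not lying above $S$. By Lemma \ref{lemsparse} and the injectivity of $c\mapsto c_j$, the number $w(\rho(c_j))$ is nonnegative, and for each $j$ it is positive for at most $k$ cycles $c\in\sC$. Hence $w(\ell_c)\neq0$ for at most $2k$ cycles $c\in\sC$.

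Since $\rho(c_1)$ is not an $S$-unit, each $c\in\sC$ has such a valuation $w_c$ with $w_c(\rho(c_1))>0$. Then also $w_c(\ell_c)>0$. Apply Lemma \ref{lemlin} in $\Qb^*\otimes\Q$, with $\phi_c=w_c$. The family $(\rho(c_1))$ has rank at least $\#\sC/k$, and the family $(\ell_c)$ has rank at least $\#\sC/2k$. Since $\dim V(\sC)$ is the rank of the group generated by the numbers $|\rho(c)|^2$, this proves (1) and (2).

For (3), let $F''$ be the compositum of $F'$ and $\tau(F')$, and put $K'=s(R\cap F'')$. Then $[K':K]\leq[F'':F]\leq D^2$. If $\sum m_c\log|\rho(c)|\in\Lambda(F')$ with integers $m_c$, then a positive power of $\prod|\rho(c)|^{2m_c}$ lies in $F''$. The same power of $\prod\ell_c^{m_c}$ then lies in $K'$. So $\dim V_{F'}(\sC)$ is at least the rank of $(\ell_c)$ in $(\Qb^*/K'^*)\otimes\Q$.

Fix $c\in\sC$. The cycle $c_j$ has more than $2k$ conjugates over $K'$, and none of them is postcritical. By Lemma \ref{lemsparse}, the set of $\sigma\in\Gal(\Qb/K')$ with $w_c(\sigma(\rho(c_j)))>0$ has measure less than $1/2$. As this holds for $j=1$ and $j=2$, some $\sigma$ satisfies $w_c(\sigma(\ell_c))=0$. The form
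$$\phi_c:=w_c-w_c\circ\sigma$$
vanishes on $K'^*$ and is nonzero on $\ell_c$. It is nonzero on $\ell_{c'}$ for at most $4k$ cycles $c'\in\sC$. Lemma \ref{lemlin} gives (3).\qed

\subsection{Proof of Theorem \ref{thmgrowth}}
If $f$ is not PCF, Theorem \ref{thmnonpcf}(3) gives $\dim V_F(\sC_n)\geq\#\sC_n/4k(f)$ for large $n$.

If $f$ is PCF and not exceptional, then it is conjugate to a map defined over $\Qb$, by Thurston's rigidity theorem \cite{DH}; see also \cite[\S2]{BIJL}. The bound was proved for such maps in \S\ref{secpcf}.

In both cases the limit follows from $\dim V(\sC_n)\leq\#\sC_n\sim d^n/n$.\qed

\section{Proofs of the applications}
\subsection{Proof of Corollary \ref{corfinite}}
For (1), take $\sE$ from Theorem \ref{thmnonpcf} with $F=\Q$ and $D=1$. By part (2) of that theorem, any finite set of cycles outside $\sE$ with exponents in $W$ has at most $2k(f)\dim W$ elements. So we can take $C=\#\sE$.

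For (2), take $\sE$ corresponding to $F$ and $D$. Suppose that $c\notin\sE$ and that $F'=F(|\rho(c)|^m)$ has degree at most $D$ over $F$. Then $V_{F'}(\{c\})=0$, contrary to Theorem \ref{thmnonpcf}(3).\qed

\subsection{Proof of Corollary \ref{coruni}}
The critical points are $0$ and the fixed point $\infty$, so $k(f)=1$. By Theorem \ref{thmnonpcf}(1), the multipliers of any $N$ distinct cycles outside $\sE$ generate a group of rank $N$.\qed

\end{document}
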